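\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\db}{\bar\partial}
\newcommand{\cR}{\mathcal R}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\nn}{\mathfrak n}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title[Complex sine-Gordon II]{Entire solutions of the complex sine-Gordon II equation: classification, density of vortices and Morse index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We classify all entire solutions of the complex sine-Gordon II equation, with no assumption on growth, energy or symmetry. A Weyl function identifies them with the holomorphic maps from the unit disc to the closed unit ball of $\C^2$. The known symmetry-breaking solutions of degree $2$ correspond to linear maps. We show that every entire solution is a locally uniform limit of vortex solutions with finite potential energy. We also prove that every vortex solution of degree $n\ge1$ has Morse index $n(n-1)$, as had been conjectured.
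\end{abstract}
\maketitle

\section{Introduction}

The complex sine-Gordon II (CSG2) equation of Getmanov \cite{G80} is
\begin{equation}\label{csg2}
\Delta\psi+\frac{(\nabla\psi)^2\bar\psi}{2-|\psi|^2}+\frac12\psi(1-|\psi|^2)(2-|\psi|^2)=0,\qquad \psi:\R^2\to\C .
\end{equation}
Throughout, $z=x+iy=re^{i\theta}$ and
\[
\partial=\partial_x-i\partial_y,\qquad \db=\partial_x+i\partial_y,\qquad \rho=1-|\psi|^2 .
\]
Thus $\partial z=2$, $\Delta=\partial\db$ and $(\nabla\psi)^2=\partial\psi\,\db\psi$. The associated energy is
\[
\mathcal E(\psi)=\int\Big[\frac{|\nabla\psi|^2}{2-|\psi|^2}+\frac14\rho^2\Big]dx\,dy .
\]
An \emph{entire solution} is a function $\psi\in C^2(\R^2;\C)$ which satisfies $|\psi|^2\neq2$ and Eq.~\eqref{csg2} at every point. We call it a \emph{vortex} if $\int\rho^2<\infty$. A vortex has modulus tending to $1$ at infinity, and so has a degree. The simplest nonconstant example is $\Psi_1=z/\sqrt{4+r^2}$.

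Eq.~\eqref{csg2} serves as an integrable model for the Ginzburg-Landau (GL) equation, whose entire solutions are only partly understood. The potential energy of GL vortices is quantized \cite{BMR94}. The radial vortices of degrees $2$ and $3$ have Morse indices $2$ and $6$ \cite{DLMWY}, stable vortices have degree $0$ or $\pm1$ \cite{LZ}, and a nonradial vortex exists in degree $8$ or $9$ \cite{CLWY}.

For the CSG2 equation, radial vortices of all degrees were obtained in \cite{BP98,OB05}. Chen-Gui-Liu-Yang-Yang \cite{CGLYY} discovered that radial symmetry can break. Their main theorem, in its form with a complex parameter $\mu$, provides the degree-2 vortices
\begin{equation}\label{family}
\frac{W_\mu}{\sqrt{|W_\mu|^2+16\,(|z^3+\mu|^2+36r^4+576r^2+2304)}},\qquad W_\mu=(r^2+24)z^2-2\mu\bar z .
\end{equation}
They also found a family of degree $3$, asked for a construction and classification in all degrees, and conjectured that their degree-2 solutions have Morse index $2$. Del Pino-Liu-Musso-Wei-Yang \cite[Section 1]{DLMWY} then conjectured the value $n(n-1)$ in degree $n$.

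We shall classify all entire solutions, whether or not they are vortices. To an entire solution $\psi$ we attach
\begin{equation}\label{defu}
\varphi=-\frac{2\,\overline{\partial\psi}}{2-|\psi|^2},\quad
u=\binom{\psi}{\varphi},\quad u^\perp=\binom{-\bar\varphi}{\bar\psi},\quad
a=\frac12\bar\psi\bar\varphi,\quad
\Gamma=\begin{pmatrix}a&0\\-\bar\psi^2&-a\end{pmatrix}.
\end{equation}
With $*$ denoting the conjugate transpose, define $\C^2$-valued functions by
\begin{equation}\label{rec}
M_0=u,\qquad M_{k+1}=\db M_k+\Gamma^*M_k+\sum_{j=0}^k(u^{\perp*}M_j)M_{k-j}.
\end{equation}
The \emph{Weyl function} of $\psi$ is the power series
\[
\mathcal M_\psi(\lambda)=\sum_{k\ge0}M_k(0)\lambda^k .
\]
Each coefficient is an explicit expression in finitely many derivatives of $\psi$ at the origin. Let $\DD$ be the open unit disc, and let $\cB$ be the set of holomorphic maps $M:\DD\to\C^2$ with $|M|\le1$, with the topology of locally uniform convergence. Our main result is the following.

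\begin{theorem}[Classification]\label{thm1}
The map $\psi\mapsto\mathcal M_\psi$ is a homeomorphism from the set of all entire solutions of the CSG2 equation, with the $C^\infty_{\rm loc}$ topology, onto $\cB$.
\end{theorem}

\begin{remark}
For the solution \eqref{family} one finds $M_0(0)=0$ and $M_1(0)=-(\mu,48)^T/\sqrt{|\mu|^2+48^2}$. This is a unit vector, so the Schwarz lemma gives
\[
\mathcal M_\psi(\lambda)=-\frac{\lambda}{\sqrt{|\mu|^2+48^2}}\binom{\mu}{48}.
\]
Theorem \ref{thm1} therefore replaces the parameter $\mu$ by two holomorphic functions, subject only to one inequality, and shows that there are no other solutions. The solution is recovered from its Weyl function by integrating the Riccati equations \eqref{ric} below.
\end{remark}

The second result shows that symmetry breaking among vortices is as strong as the equation permits.

\begin{theorem}[Density]\label{thm2}
Every entire solution of the CSG2 equation is a limit of vortices in $C^\infty_{\rm loc}$.
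\end{theorem}

For instance, if $\Delta h+\sin h=0$ on $\R^2$ and $|h|\le\pi$, then the real solution $\sqrt2\sin(h/4)$ is such a limit.

A \emph{Jacobi field} is a solution of the linearization of Eq.~\eqref{csg2} at $\psi$. Let $\nul\psi$ be the real dimension of the space of bounded Jacobi fields. The Morse index $\ind\psi$ is the maximal dimension of a real subspace of $C_c^\infty(\R^2;\C)$ on which the second variation of $\mathcal E$ is negative definite. The third result proves both conjectures recalled above.

\begin{theorem}[Morse index]\label{thm3}
Every vortex $\psi$ of degree $\pm n$, $n\geq0$, radial or not, satisfies
\[
\ind\psi=n(n-1),\qquad \nul\psi=2n+1 .
\]
\end{theorem}

Let us describe the proofs and the origin of the tools. In Section \ref{s2} we prove a universal bound and construct a solution from each element of $\cB$. We use a $3\times3$ Lax pair of the kind known from symmetric space sine-Gordon models \cite{FGHM}, in a form which we verify directly. In Section \ref{s3} we show that the Weyl function of any solution lies in $\cB$. The model for this part is the description of generalized reflectionless Schr\"odinger potentials by Weyl functions; see \cite{K18,M91}. Section \ref{s4} introduces a B\"acklund transformation which changes the degree; for radial solutions, a transformation with this effect is given in \cite{OB05}. In Section \ref{s5} we combine it with a loop group factorization (cf.\ \cite{PS86}) to prove Theorem \ref{thm2}. Sections \ref{s6} and \ref{s7} prove Theorem \ref{thm3}. As in the work of Liu-Wei \cite{LW22} on the real sine-Gordon equation, knowledge of the kernel allows us to deform a solution without changing its index. We deform a vortex of degree $n$ until it splits into one of degree $1-n$ and a regular polygon of $2n-1$ simple vortices. The Hessian of the point-vortex energy then appears, as it does for the GL equation \cite{S05}.

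We do not determine the Morse index of solutions with infinite potential energy.

\section{The Lax pair and the construction of entire solutions}\label{s2}

Entire solutions are smooth by elliptic regularity. Applying $\db$ to the relation $\partial\psi=-\frac12(2-|\psi|^2)\bar\varphi$, we get
\[
\Delta\psi+\frac{(\nabla\psi)^2\bar\psi}{2-|\psi|^2}=-\frac12(2-|\psi|^2)\,\overline{(\partial\varphi+a\varphi)} .
\]
Hence Eq.~\eqref{csg2}, together with the definition of $\varphi$, is equivalent to
\begin{equation}\label{sys}
\partial\psi=-\bar\varphi+a\psi,\quad \partial\varphi=\rho\bar\psi-a\varphi,\qquad\text{that is,}\qquad \partial u=u^\perp+\Gamma u .
\end{equation}
From \eqref{sys} and the Leibniz rule we obtain
\begin{gather}
\partial\bar a=\tfrac12(\rho|\psi|^2-|\varphi|^2),\qquad \db u^\perp+\Gamma^*u^\perp=-u,\label{id1}\\
\partial\Gamma^*+\db\Gamma+[\Gamma^*,\Gamma]=uu^*-u^\perp u^{\perp*}.\label{id2}
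\end{gather}
Indeed, both sides of \eqref{id2} are Hermitian and traceless, and the first row of the left side is
\[
(2\partial\bar a+|\psi|^4,\ -2\psi\partial\psi+2a\psi^2)=(|\psi|^2-|\varphi|^2,\ 2\psi\bar\varphi).
\]

\begin{lemma}\label{bound}
Every entire solution satisfies $|u|\le1$ and $|\nabla\psi|^2\le\rho$. Either $\rho>0$ everywhere, or $\psi$ is a constant of modulus one. Moreover, with universal constants,
\begin{equation}\label{der}
|\nabla^k\psi|\le C_k\sqrt\rho,\qquad|\nabla^k\rho|\le C_k\rho,\qquad k\ge1 .
\end{equation}
\end{lemma}

\begin{proof}
Put $p=(\db+\Gamma^*)u$. The left side of \eqref{id2} is $[\partial-\Gamma,\db+\Gamma^*]$, so \eqref{sys}--\eqref{id2} give $(\partial-\Gamma)p=(|u|^2-1)u$. Since $\partial|u|^2=p^*u$, it follows that
\[
\Delta|u|^2=|p|^2+|u|^2(|u|^2-1).
\]
We apply the Keller-Osserman argument. The function $F=|u|^2-1$ satisfies $\Delta F\ge F^2$ where $F>0$, while $b=24R^2(R^2-r^2)^{-2}$ satisfies $\Delta b\le b^2$ in $B_R$. So $F-b$ has no positive maximum in $B_R$, and $F\le b$. Letting $R\to\infty$ gives $|u|\le1$.

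In particular $|\partial\psi|^2\le|\varphi|^2\le\rho$. The same holds for the solution $\bar\psi$, whence $|\nabla\psi|^2\le\rho$. The equation now gives $|\Delta\psi|\le2\rho$ and $|\Delta\rho|\le6\rho$. By the Harnack inequality, $\sup_{B_2(z)}\rho\le C\rho(z)$, which proves the alternative. Finally, $\Delta\psi$ and $\Delta\rho$ are sums of terms quadratic in $\nabla\psi$ or linear in $\rho$, with coefficients smooth in $\psi$. Interior estimates for $\psi-\psi(z)$ and $\rho$ on $B_2(z)$ yield \eqref{der}.
\end{proof}

For $\lambda\ne0$ consider the following system for $S=(s_0,Y)\in\C\times\C^2$:
\begin{equation}\label{lax}
\partial S=US,\quad\db S=VS,\qquad
U=\begin{pmatrix}\lambda&-\lambda u^*\\u^\perp&\Gamma\end{pmatrix},\quad
V=\begin{pmatrix}-\lambda^{-1}&u^{\perp*}\\-\lambda^{-1}u&-\Gamma^*\end{pmatrix}.
\end{equation}
With $E_1=\partial u-u^\perp-\Gamma u$, $E_2=\db u^\perp+\Gamma^*u^\perp+u$, and $E_3$ the left side of \eqref{id2} minus its right side, we have
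\begin{equation}\label{zc}
\db U-\partial V+[U,V]=\begin{pmatrix}0&-\lambda E_1^*-E_2^*\\ \lambda^{-1}E_1+E_2&E_3\end{pmatrix}=0 .
\end{equation}
Thus \eqref{lax} is compatible. Note that \eqref{zc} was derived from \eqref{sys} without commuting $\partial$ and $\db$. The quotient $M=Y/s_0$ satisfies the Riccati equations
\begin{equation}\label{ric}
\begin{aligned}
\partial M&=u^\perp+\Gamma M-\lambda(1-u^*M)M,\\
\db M&=\lambda^{-1}(M-u)-\Gamma^*M-(u^{\perp*}M)M .
\end{aligned}
\end{equation}

\begin{remark}\label{uniq}
Suppose that $M(z,\lambda)$ is smooth on $\C\times\DD$, is holomorphic in $\lambda$, and solves \eqref{ric} for $\lambda\neq0$. By the second equation, its Taylor coefficients obey \eqref{rec}. Hence $M(z,0)=u(z)$ and $M(0,\cdot)=\mathcal M_\psi$.
\end{remark}

Now forget $\psi$, and define $u$ to be the value of $M$ at $\lambda=0$. The right sides of \eqref{ric} become continuous real polynomial maps $F_1,F_2$ of the Banach space $H^\infty(\DD;\C^2)$ into itself. Define the vector fields
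\[
\mathcal X=\tfrac12(F_1+F_2),\qquad \mathcal Y=\tfrac i2(F_1-F_2).
\]
Then \eqref{ric} reads $\partial_xM=\mathcal X(M)$, $\partial_yM=\mathcal Y(M)$.

\begin{lemma}\label{flow}
The vector fields $\mathcal X,\mathcal Y$ commute, and their integral curves starting in $\cB$ exist for all time and stay in $\cB$. Every element of $\cB$ is the Weyl function of an entire solution.
\end{lemma}

\begin{proof}
Regard $\partial=\mathcal X-i\mathcal Y$ and $\db=\mathcal X+i\mathcal Y$ as derivations acting on smooth complex functions on $H^\infty$. The evaluation maps $M\mapsto M(\lambda)$ satisfy \eqref{ric} by definition. At $\lambda=0$ the first equation is \eqref{sys}, so \eqref{zc} holds for these derivations. For $\lambda\neq0$ and $S=(1,M(\lambda))$, the equations \eqref{ric} say that $(\partial-U)S$ and $(\db-V)S$ are scalar multiples of $S$. Hence so is
\[
[\partial-U,\db-V]S=[\partial,\db]S .
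\]
The first component of this vector is zero, so the vector vanishes. As $\lambda$ is arbitrary, $[\mathcal X,\mathcal Y]=0$.

For the boundary values on $|\lambda|=1$, \eqref{ric} gives
\[
\partial(1-|M|^2)=-M^*\partial M-(\db M)^*M=(\lambda u^*M-M^*u^\perp)(1-|M|^2).
\]
Along an integral curve of $\mathcal X$ or $\mathcal Y$, the function $1-|M|^2\in L^\infty(\partial\DD)$ is therefore its initial value times a positive exponential factor. So $\cB$ is invariant. The vector fields are bounded and Lipschitz on bounded sets, hence these curves are global.

Given $M^0\in\cB$, let $M(z,\cdot)=e^{x\mathcal X}e^{y\mathcal Y}M^0$. Then $u(z)=M(z,0)$ solves \eqref{sys} and $|u|\le1$. Its first component is an entire solution, whose Weyl function is $M^0$ by Remark \ref{uniq}.
\end{proof}

\section{The Weyl function of an entire solution}\label{s3}

We pass to the coordinates $s=(s_0,s_+,s_-)=(s_0,Y_1,\lambda Y_2)$. Set $J=\operatorname{diag}(1,-1,-1)$ and
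\[
\langle s,\tilde s\rangle=s_0\tilde s_0-s_+\tilde s_--s_-\tilde s_+,\qquad H(s)=s^*Js .
\]
Then \eqref{lax} becomes
\begin{equation}\label{lax2}
\partial s=As+\lambda\langle v,s\rangle v,\qquad \db s=-JA^*Js-\lambda^{-1}\langle w,s\rangle w,
\end{equation}
where
\[
v=\begin{pmatrix}1\\0\\\bar\psi\end{pmatrix},\qquad w=\begin{pmatrix}1\\\psi\\0\end{pmatrix},\qquad
A=\begin{pmatrix}0&0&-\bar\varphi\\-\bar\varphi&a&0\\0&0&-a\end{pmatrix}.
\]
We have $\langle v,s\rangle=w^*Js$, $\langle w,s\rangle=v^*Js$, $\langle v,v\rangle=\langle w,w\rangle=1$ and $\langle v,w\rangle=\rho$.

\begin{lemma}\label{weyl}
For every entire solution, \eqref{ric} has a smooth solution $M$ on $\C\times\DD$ such that $M(z,\cdot)\in\cB$ for all $z$.
\end{lemma}

\begin{proof}
If $\rho\equiv0$, take $M\equiv u$. From now on $\rho>0$. By Lemma \ref{bound} the coefficients of \eqref{lax2} are bounded, so its solutions satisfy
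\begin{equation}\label{growth}
|s(z)|\le e^{C|z-\tilde z|}|s(\tilde z)|,
\end{equation}
with $C$ locally uniform in $\lambda\ne0$.

\medskip\noindent\textbf{Step 1. A Lyapunov function.}
Fix $\lambda_0$ with $0<\kappa=|\lambda_0|<1$, and put $\delta=\kappa^{-1}-\kappa$ and $\nu=\bar\lambda_0/\kappa$. A prime denotes $\nu\partial+\bar\nu\db$, the derivative along the lines $t\mapsto z+2t\nu$. Let $s$ solve \eqref{lax2} with $\lambda=\lambda_0$, and set
\begin{gather*}
b_1=\langle v,s\rangle,\qquad b_2=\langle w,s\rangle,\qquad b_0=s_0-\bar\psi s_+-\psi s_-,\\
P=|b_0|^2+\rho(|s_+|^2+|s_-|^2).
\end{gather*}
The terms containing $A$ do not contribute to $H'$, and expanding the squares gives $2\re(b_1\bar b_2)=H+P$. Therefore
\begin{equation}\label{Hmon}
H'=-2\delta\re(b_1\bar b_2)=-\delta H-\delta P .
\end{equation}
The form $P$ degenerates where $\rho$ is small, and we compensate for this with a second form. Clearly $\rho|s|^2\le CP$. Since $s_0=b_1+b_2-b_0$, $\bar\psi s_+=b_2-b_0$ and $\psi s_-=b_1-b_0$, we also have
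\[
|s|^2\le C(P+|b_1|^2+|b_2|^2).
\]
By Lemma \ref{bound},
\[
b_1'=\kappa b_1+O(\sqrt\rho\,|s|),\qquad b_2'=-\kappa^{-1}b_2+O(\sqrt\rho\,|s|).
\]
So $H_1=|b_2|^2-|b_1|^2$ satisfies
\[
H_1'+\delta H_1\le-(\kappa+\kappa^{-1})(|b_1|^2+|b_2|^2)+C\sqrt P\,(|b_1|+|b_2|)\le-|b_1|^2-|b_2|^2+CP .
\]
For a small $\varepsilon>0$, the Hermitian form $\Lambda=H+\varepsilon H_1$ therefore satisfies
\begin{equation}\label{lyap}
\Lambda'+\delta\Lambda\le-c|s|^2,\qquad|\Lambda-H|\le\tfrac12|s|^2 ,
\end{equation}
with $c>0$ independent of $z$. After decreasing $c$, this remains true for all $\lambda$ near $\lambda_0$, with the same $\Lambda,\delta,\nu$.

\medskip\noindent\textbf{Step 2. The decaying line.}
We use the classical link between Lyapunov functions and dichotomies (cf.\ \cite{C78}). Let $\lambda$ be near $\lambda_0$, consider the ray $z=2t\nu$, $t\geq0$, and choose $\gamma>0$ with $\gamma|\Lambda|\le c|s|^2$. If $\Lambda<0$ somewhere on the ray, then $e^{\delta t}\Lambda\to-\infty$. Otherwise $0\le\Lambda\le Ce^{-(\delta+\gamma)t}$ and $c\int_t^{t+1}|s|^2\le\Lambda(t)$, so that \eqref{growth} gives
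\begin{equation}\label{decay}
|s|^2=O(e^{-(\delta+\gamma)t}).
\end{equation}
Thus the solutions with $\Lambda\ge0$ on the ray are exactly those for which $e^{\delta t}|s|^2$ is bounded. They form a vector space $\ell_{\lambda_0}(\lambda)$. Its dimension is at most one, because $\Lambda$ is negative definite on $\{s_0=0\}$.

For $T>0$ take the solution with $s(2T\nu)=(1,0,0)$. By \eqref{lyap} it has $\Lambda>0$ for $0\le t\le T$. In particular $|s_+|^2+|s_-|^2<3|s_0|^2$ at the origin. We normalize it by $s_0(0)=1$ and let $T\to\infty$ along a subsequence. Montel's theorem gives a generator of $\ell_{\lambda_0}(\lambda)$ which is holomorphic in $\lambda$.

The quantities $\nu$ and $\delta$ depend continuously on $\lambda_0$. By \eqref{growth} and \eqref{decay}, it follows that $\ell_{\lambda_0}(\lambda)=\ell_\lambda(\lambda)$ for $\lambda$ close enough to $\lambda_0$. So the line $\ell(\lambda)=\ell_\lambda(\lambda)$ depends holomorphically on $\lambda\in\DD\setminus\{0\}$.

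\medskip\noindent\textbf{Step 3. Extension to $\lambda=0$.}
Let $0\neq s\in\ell(\lambda_0)$. By \eqref{growth}, the estimate \eqref{decay} holds on every ray $z+2t\nu$. On such a ray $e^{\delta t}H$ tends to $0$, and it is nonincreasing by \eqref{Hmon}. Hence $H(s)\ge0$ on the whole plane.

It follows that $m=(m_+,m_-)=(s_+,s_-)/s_0$ is well defined and $|m|\le1$. The singularity at $\lambda=0$ is removable, and by Cauchy's formula $m$ is smooth on $\C\times\DD$. The second equation in \eqref{lax2} gives
\[
\lambda\,\db m=(1-\psi m_-)\big(m-(\psi,0)\big)+O(\lambda).
\]
Since $|\psi|<1$, this forces $m(z,0)=(\psi,0)$. Therefore $M=(m_+,m_-/\lambda)$ is holomorphic in $\DD$ and solves \eqref{ric}. As $|M|\le1/|\lambda|$, the maximum principle gives $|M|\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Lemma \ref{weyl} and Remark \ref{uniq}, $\mathcal M_\psi=M(0,\cdot)$ belongs to $\cB$. The map is onto by Lemma \ref{flow}.

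Since $\mathcal X$ and $\mathcal Y$ are bounded on $\cB$, the map $z\mapsto M(z,\cdot)$ is Lipschitz into $H^\infty$. It therefore solves $\partial_xM=\mathcal X(M)$, $\partial_yM=\mathcal Y(M)$ in that space. By uniqueness for ordinary differential equations, $M(z,\cdot)=e^{x\mathcal X}e^{y\mathcal Y}\mathcal M_\psi$. So $\mathcal M_\psi$ determines $\psi$.

Each $M_k(0)$ depends continuously on $\psi$, and in $\cB$ convergence of the Taylor coefficients is equivalent to locally uniform convergence. The set of entire solutions is compact by Lemma \ref{bound}. Hence our continuous bijection is a homeomorphism.
\end{proof}

\section{The B\"acklund transformation and vortex solutions}\label{s4}

Let $\psi$ be an entire solution. Since $\partial\bar a$ is real, there is a positive function $f$ with $\partial f=2af$. By \eqref{sys} we have $\db(-f\bar\psi^2)=2f\rho\bar\psi\varphi=\partial(f\varphi^2)$. So there is a function $g$ with
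\[
\partial g=-f\bar\psi^2,\qquad\db g=f\varphi^2 .
\]
The functions $\chi=(g+t)/f$, $t\in\C$, are precisely the solutions of
\begin{equation}\label{chi}
\partial\chi=-2a\chi-\bar\psi^2,\qquad\db\chi=-2\bar a\chi+\varphi^2 .
\end{equation}
For such a $\chi$ define
\begin{equation}\label{BT}
D=\sqrt{1+|\chi|^2},\qquad\cR=\frac1D\begin{pmatrix}-\chi&1\\-1&-\bar\chi\end{pmatrix}\in SU(2),\qquad
\tilde u=\binom{\tilde\psi}{\tilde\varphi}=\cR u .
\end{equation}
We call $\tilde\psi=(\varphi-\chi\psi)/D$ a \emph{transform} of $\psi$, and also denote it by $\psi_t$.

\begin{lemma}\label{back}
The vector $\tilde u$ solves \eqref{sys}, and $\mathcal M_{\tilde\psi}=\cR(0)\mathcal M_\psi$. The function $-\bar\chi$ solves \eqref{chi} for $\tilde u$, and the corresponding transform of $\tilde\psi$ is $-\psi$.
\end{lemma}

\begin{proof}
Form $\tilde a,\tilde\Gamma$ from $\tilde u$ as in \eqref{defu}. From \eqref{chi} and \eqref{BT},
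\begin{gather}
\partial\chi=D\bar\psi\bar{\tilde\varphi},\quad\partial\bar\chi=D\bar\varphi\bar{\tilde\psi},\quad
\bar\chi\tilde\psi+\tilde\varphi=-D\psi,\quad\tilde\psi-\chi\tilde\varphi=D\varphi,\label{rel}\\
\partial D^2=-4a|\chi|^2-\bar\chi\bar\psi^2+\chi\bar\varphi^2=-2(a+\tilde a)D^2.\notag
\end{gather}
Hence the identity $\partial\cR+\cR\Gamma=\tilde\Gamma\cR$ is equivalent to
\[
\begin{pmatrix}a\chi&-a\\-a+\bar\chi\bar\psi^2&a\bar\chi-\partial\bar\chi\end{pmatrix}
=\begin{pmatrix}-a&0\\-\bar{\tilde\psi}^2&-a-2\tilde a\end{pmatrix}
\begin{pmatrix}-\chi&1\\-1&-\bar\chi\end{pmatrix},
\]
which follows from \eqref{rel}. Since $\cR\in SU(2)$, we also have $\db\cR-\cR\Gamma^*=-\tilde\Gamma^*\cR$ and $\tilde u^\perp=\cR u^\perp$. So $\tilde u$ solves \eqref{sys}, and $\cR M$ solves \eqref{ric} for $\tilde u$. Remark \ref{uniq} identifies the Weyl function. The last assertion follows from \eqref{rel} and $\cR(-\bar\chi)\cR(\chi)=-I$.
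\end{proof}

Now let $\psi$ be a vortex. Since $\rho$ is Lipschitz and lies in $L^2$, it tends to $0$ at infinity. Let $d$ be the degree. Where $\psi\ne0$ we write
\[
\psi=e^{\ell+i\vartheta},\qquad G=\frac{|\psi|^2}{2-|\psi|^2}.
\]
The current $G\nabla\vartheta=\im(\bar\psi\nabla\psi)/(2-|\psi|^2)$ is smooth and divergence free on $\R^2$, and
\begin{equation}\label{logf}
\partial\log f=2a=\partial\log(1+\rho)-2iG\,\partial\vartheta .
\end{equation}
By the Sobolev and Morrey inequalities, a function whose gradient lies in $L^{3/2}\cap L^4$ outside a disc has a finite limit at infinity. We combine this with a perturbation argument of Meyers type.

\begin{lemma}\label{Lp}
Let the function $\omega$ and the vector field $F$ be real and smooth outside a disc, with $\nabla\omega\in L^4$ and $F\in L^{3/2}\cap L^4$. If $G\nabla\omega+F$ is divergence free and has zero flux through large circles, then $\nabla\omega\in L^{3/2}$ near infinity.
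\end{lemma}

\begin{proof}
Write $G\nabla\omega+F=\nabla^\perp h$, and extend $\omega,h$ smoothly from a neighbourhood of infinity to $\R^2$. For large $R$ and $b=(1-G)\mathbf 1_{\{r>R\}}$, we have $\nabla\omega-\nabla^\perp h=b\nabla\omega+\tilde F$ with $\tilde F\in L^{3/2}\cap L^4$. The Helmholtz projection $\Pi$ onto gradients is bounded on $L^p$ for $1<p<\infty$, and $\nabla\omega=\Pi(b\nabla\omega)+\Pi\tilde F$. If $R$ is large, $\Pi b$ is a contraction both on $L^4$ and on $L^{3/2}\cap L^4$. The two fixed points coincide.
\end{proof}

\begin{lemma}\label{vortex}
Let $\psi$ be a vortex of degree $d$, and put $N=1-2d$.
\begin{enumerate}
\item[(a)] We have $\psi=ce^{id\theta}+o(1)$ at infinity, with $|c|=1$. The functions $f,g$ can be normalized so that
\begin{equation}\label{asym}
f=r^{N-1}(1+o(1)),\qquad\nabla^k\Big(g+\frac{\bar c^2z^N}{2N}\Big)=o(r^{N-k}),\quad k=0,1 .
\end{equation}
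\item[(b)] $\int\rho^2=4\pi d^2$. In particular, $\psi$ is constant if $d=0$.
\item[(c)] Every $\psi_t$ is a vortex. If $d\le0$, or if $t=0$, then $\psi_t$ has degree $1-d$ and $|\chi|/r$ has a positive finite limit at infinity.
\item[(d)] If $d\ge1$, then $\psi$ is a transform of a vortex of degree $1-d$. For every $d$ we have $\rho=O(r^{-2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $\omega=\vartheta-d\theta$. Then $\nabla\omega\in L^4$ by Lemma \ref{bound}, and $\rho/r\in L^{3/2}\cap L^4$ by H\"older's inequality. Lemma \ref{Lp} with $F=(G-1)d\nabla\theta$ shows that $\nabla\omega\in L^{3/2}\cap L^4$, so $\omega$ has a limit. By \eqref{logf},
\[
\big|\nabla\log\big(fr^{2d}/(1+\rho)\big)\big|\le C(|\nabla\omega|+\rho/r).
\]
So $fr^{2d}$ has a positive limit, which we normalize to be $1$. Then $\partial g=-\bar c^2z^{N-1}+o(r^{N-1})$ and $\db g=o(r^{N-1})$. Integration gives \eqref{asym}, where for $N<0$ we choose $g$ to vanish at infinity.

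(b) We argue as in \cite{BMR94}. The Pohozaev identity reads
\[
\frac12\int_{B_R}\rho^2=R\int_{\partial B_R}\Big[\frac{R^{-2}|\partial_\theta\psi|^2-|\partial_r\psi|^2}{1+\rho}+\frac{\rho^2}4\Big].
\]
Since $\rho,\nabla\rho,\nabla\omega\in L^2$, we have $R\int_{\partial B_R}(\rho^2+|\nabla\rho|^2+|\nabla\omega|^2)\to0$ along a sequence $R\to\infty$. Along this sequence the right side tends to $2\pi d^2$.

(c) Since $|\tilde u|=|u|$ and $|\tilde\varphi|\le D^{-1}+|\varphi|$,
\begin{equation}\label{rhot}
1-|\psi_t|^2=1-|u|^2+|\tilde\varphi|^2\le3\rho+2D^{-2}.
\end{equation}
By \eqref{asym}, $|\chi|$ grows at least linearly, so $\psi_t$ is a vortex. If $d\le0$ or $t=0$, then $\chi=-\bar c^2re^{iN\theta}(1+o(1))/(2N)$. As $\psi_t=-\psi\chi/|\chi|+o(1)$, the degree is $d+N=1-d$.

(d) By Lemma \ref{back}, $\psi$ is a transform of $-\psi_0$. The decay follows from \eqref{rhot} by induction on $|d|$, starting from (b) and using that conjugation reverses the degree.
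\end{proof}

\section{Density of vortex solutions}\label{s5}

We first find the effect of conjugation on the Weyl function. Let $\sigma$ exchange the last two coordinates of $\C^3$, so that $H(s)=\langle s,\sigma\bar s\rangle$. Define
\[
Ks=\sigma\Big(-s+\frac{\langle v+w,s\rangle}{2-|\psi|^2}(v+w)\Big).
\]
Since $\langle v+w,v+w\rangle=2(2-|\psi|^2)$ and $\sigma\overline{(v+w)}=v+w$, the matrix $K$ preserves $\langle\cdot,\cdot\rangle$ and $H$. Moreover,
\begin{equation}\label{Knull}
K(0,1,0)=-\frac{(2\bar\psi,\bar\psi^2,2)}{2-|\psi|^2},\qquad K(2\bar\psi,2,\bar\psi^2)=-(2-|\psi|^2)(0,0,1).
\end{equation}
We say that $s(\lambda)$ \emph{represents} $M\in\cB$ if $M=(s_+,s_-/\lambda)/s_0$.

\begin{lemma}\label{conj}
If $s$ represents $\mathcal M_\psi$, then $K(0)s$ represents $\mathcal M_{\bar\psi}$.
\end{lemma}

\begin{proof}
Let a hat denote the quantities attached to $\bar\psi$. Then $Kv=\hat v$ and $Kw=\hat w$. The matrix $Z=(\partial K+KA)K^{-1}-\hat A$ is skew for $\langle\cdot,\cdot\rangle$. It annihilates $\hat w$, because $\partial w=Aw$ and $\partial\hat w=\hat A\hat w$. Hence it acts by opposite scalars on the two null lines orthogonal to $\hat w$.

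One of these lines is spanned by $p=K(0,1,0)$. The last component of $Zp$ is $(\partial+a+\hat a)p_-$. This vanishes by \eqref{Knull}, since $a+\hat a=\partial\log(2-|\psi|^2)$. So $Z=0$. As $K$ preserves $H$, it maps solutions of \eqref{lax2} for $\psi$ to solutions for $\bar\psi$, and it preserves the condition $H\ge0$. Since $Kw=\hat w$, Remark \ref{uniq} applies and gives the claim.
\end{proof}

Call a polynomial $s:\C\to\C^3$ \emph{admissible} if
\[
s_0\ne0\text{ on }\overline\DD,\qquad s_-(0)=0,\qquad H(s)=0\text{ on }\partial\DD,\qquad\langle s(\lambda),s(-\lambda)\rangle\equiv1 .
\]
By the maximum principle and Theorem \ref{thm1}, it represents the Weyl function of an entire solution $\psi$.

\begin{lemma}\label{adm}
This solution is a vortex.
\end{lemma}

\begin{proof}
We use induction on the degree $k$ of $s$. If $k=0$, then $|\psi(0)|=1$ and $\psi$ is constant.

Let $k\ge1$, and let $p$ be the leading coefficient of $s$. The last two conditions give $s(0)^*Jp=0$ and $\langle p,p\rangle=0$. Since $s(0)=\pm(1,\psi(0),0)$, the vector $p$ is proportional to $(0,0,1)$ or to $(2\bar\psi,2,\bar\psi^2)|_{z=0}$. In the second case we replace $\psi$ by $\bar\psi$ and $s$ by $K(0)s$, which is again admissible. By \eqref{Knull} we may thus assume the first case.

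Then $s_0$ and $Y=(s_+,s_-/\lambda)$ have degree less than $k$. We have
\begin{equation}\label{det}
\langle s(\lambda),s(-\lambda)\rangle=s_0(\lambda)s_0(-\lambda)+\lambda\det\big(Y(\lambda),Y(-\lambda)\big).
\end{equation}
So admissibility is preserved when $Y$ is multiplied by a matrix in $SU(2)$. Choose this matrix so that the coefficient of $\lambda^{k-1}$ in $Y_2$ vanishes. The new polynomial has degree less than $k$, and hence belongs to a vortex.

It remains to see that $SU(2)$ preserves the set of Weyl functions of vortices. The matrices $\cR(0)$ do so by Lemmas \ref{back} and \ref{vortex}(c), and $\chi(0)\in\C$ is arbitrary. The diagonal matrices correspond to $\psi\mapsto e^{i\beta}\psi$. Together they generate $SU(2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
By Theorem \ref{thm1} and Lemma \ref{adm}, it suffices to show that the maps represented by admissible polynomials are dense in $\cB$. For a function $h$ of $\lambda$ we write $\check h(\lambda)=h(-\lambda)$.

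\medskip\noindent\textbf{Step 1. Reduction to inner functions.}
Polynomials $P$ with $0<|P|<1$ on $\partial\DD$ and $P(1)^*P(-1)\ne0$ are dense in $\cB$. Given such a $P$, take $h$ holomorphic near $\overline\DD$ with $|h|^2=|P|^{-2}-1$ on $\partial\DD$. On the circle, $P^\perp$ is a polynomial in $1/\lambda$. So for large $k$ the maps
\[
M=P\pm\lambda^khP^\perp
\]
are holomorphic near $\overline\DD$ and have norm one on $\partial\DD$. They tend to $P$ in $\cB$ as $k\to\infty$.

The average of $M(1)^*M(-1)$ over both signs and both parities of $k$ is $P(1)^*P(-1)$. We may therefore assume $M(1)^*M(-1)\neq0$. The even function $F=\lambda\det(M,\check M)$ then satisfies $|F|\le|\lambda|$ and $|F(1)|<1$. By analyticity, $|F|=1$ at only finitely many points of $\overline\DD$. Replacing $M$ by $e^{i\varepsilon}M$, we can arrange that $F\ne-1$ on $\overline\DD$. Put $s_0=(1+F)^{-1/2}$, which is even and has positive real part. By \eqref{det}, $M$ is represented by a map $s$, holomorphic near $\overline\DD$, which satisfies the four conditions of admissibility. We shall approximate $s$ uniformly on $\overline\DD$ by admissible polynomials.

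\medskip\noindent\textbf{Step 2. Approximation of the reflected vector.}
Let $\mathcal A$ be the algebra of absolutely convergent Fourier series on $\partial\DD$. For $p,q\in\mathcal A^3$ put
\[
(p,q)=\langle p,\check q\rangle\in\mathcal A,\qquad p^\dagger(\lambda)=\sigma\overline{p(-\lambda)} .
\]
Then $(p,p^\dagger)=H(p)$. Hence $(s,s)=(s^\dagger,s^\dagger)=1$ and $(s,s^\dagger)=0$. If $(p,p)=(q,q)=1$ and $\beta=1+(p,q)$ is invertible in $\mathcal A$, define the matrix $S_{p,q}$ by
\[
S_{p,q}\xi=\xi-\beta^{-1}(\xi,p+q)(p+q).
\]
It sends $p$ to $-q$. It is an isometry of $(\cdot,\cdot)$, because $(p+q,p+q)=\beta+\check\beta$.

Let $S=S_{(1,0,0),s}$. It is holomorphic near $\overline\DD$, since $\re s_0>0$. We have $s^\dagger=S(0,b,c)$, where $b,c\in\mathcal A$ and
\begin{equation}\label{bez}
b\check c+c\check b=-1 .
\end{equation}
We claim that $(b,c)$ is a limit of pairs of Laurent polynomials satisfying \eqref{bez}. Take a Laurent polynomial $b_1$ near $b$ such that $b_1$ and $\check b_1$ have no common zero in $\C\setminus\{0\}$. Then $c_1=-c/(b_1\check c+c\check b_1)$ is near $c$, and $(b_1,c_1)$ satisfies \eqref{bez}. B\'ezout's identity, symmetrized under $\lambda\mapsto-\lambda$, gives a Laurent polynomial $c_0$ such that $(b_1,c_0)$ satisfies \eqref{bez} too. It follows that $c_1=c_0+b_1o$, where $o=\check c_1c_0-c_1\check c_0$ is odd. Replacing $o$ by a partial sum of its Fourier series preserves \eqref{bez}. This proves the claim.

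Applying $S$, we obtain vectors $\tau$, arbitrarily close to $s^\dagger$, which have finitely many negative Fourier modes and satisfy $(\tau,\tau)=1$ and $(s,\tau)=0$.

\medskip\noindent\textbf{Step 3. Factorization.}
The isometry $T=S_{s^\dagger,\tau}S_{s^\dagger,s^\dagger}$ is close to the identity, and $Ts=s$, $Ts^\dagger=\tau$.

Let $\mathfrak g$ be the real Banach space of $3\times3$ matrices over $\mathcal A$ which are skew for $(\cdot,\cdot)$. Skewness is a condition on each Fourier coefficient separately. Let $\mathfrak g_+$ consist of the elements with no negative modes, and $\mathfrak g_\R$ of those commuting with $\dagger$. Conjugation by $\dagger$, written $X\mapsto X^\dagger$, preserves $\mathfrak g$ and exchanges positive and negative modes. If $X_-$ is the negative part of $X\in\mathfrak g$, then
\[
X=(X-X_--X_-^\dagger)+(X_-+X_-^\dagger)\in\mathfrak g_++\mathfrak g_\R .
\]
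So the map $(X_1,X_2)\mapsto\log(e^{X_1}e^{X_2})$ from $\mathfrak g_+\times\mathfrak g_\R$ to $\mathfrak g$ has surjective differential at $0$. By the Lyusternik-Graves theorem it is open at $0$. Hence $T=e^{X_1}e^{X_2}$ with $X_1\in\mathfrak g_+$ and $X_2\in\mathfrak g_\R$ small. Put $\hat s=e^{X_2}s$. Then
\[
\hat s=e^{-X_1}s,\qquad\hat s^\dagger=e^{-X_1}\tau,\qquad(\hat s,\hat s)=1,\qquad(\hat s,\hat s^\dagger)=0 .
\]
By the first formula $\hat s$ has no negative modes, and by the second it has finitely many positive ones. So $\hat s$ is a polynomial, and it is uniformly close to $s$ on $\overline\DD$.

It remains to arrange that $\hat s_-(0)=0$. The constant matrices
\[
\exp\begin{pmatrix}0&\bar\varepsilon&\varepsilon\\\varepsilon&0&0\\\bar\varepsilon&0&0\end{pmatrix},\qquad\varepsilon\in\C,
\]
preserve $\langle\cdot,\cdot\rangle$ and $H$, and they change $s_-(0)$ by $\bar\varepsilon+O(|\varepsilon|^2)$. By the implicit function theorem, one of them, with $\varepsilon$ small, makes $\hat s$ admissible.
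\end{proof}

\section{Jacobi fields and stability of vortex solutions}\label{s6}

Let $Q_\psi(\xi)$ be the coefficient of $\varepsilon^2$ in $\mathcal E(\psi+\varepsilon\xi)$, for $\xi\in C_c^\infty$. We choose a convenient density for it. Fix a smooth function $\beta$ with $\beta(t)=1/t$ for $t\ge1/4$. Let $q(\xi)$ be the coefficient of $\varepsilon^2$ in the energy density of
\[
\psi+\varepsilon\xi+\tfrac12\varepsilon^2\beta(|\psi|^2)\bar\psi\xi^2 .
\]
Since $\psi$ is a critical point, $Q_\psi=\int q$. Everywhere, $q(\xi)\ge\frac14|\nabla\xi|^2-C|\xi|^2$.

Where $|\psi|>1/2$, write $\xi=\psi(\alpha+i\omega)$. There our variation agrees with $\psi e^{\varepsilon(\alpha+i\omega)}$ to second order. Regard $G$ and $W=\rho^2/4$ as functions of $\ell=\log|\psi|$, and let primes now denote $d/d\ell$. Then
\begin{equation}\label{q}
\begin{aligned}
q(\xi)={}&G(|\nabla\alpha|^2+|\nabla\omega|^2)+2G'\alpha(\nabla\ell\cdot\nabla\alpha+\nabla\vartheta\cdot\nabla\omega)\\
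&+\tfrac12\big(G''(|\nabla\ell|^2+|\nabla\vartheta|^2)+W''\big)\alpha^2 .
\end{aligned}
\end{equation}
As $G(0)=1$ and $W''(0)=2$, Lemma \ref{bound} gives
\begin{equation}\label{coer}
q(\xi)=(1+O(\sqrt\rho))\,\nn(\xi),\qquad\nn(\xi)=|\nabla\alpha|^2+|\nabla\omega|^2+\alpha^2 .
\end{equation}
Fix a universal $\rho_0\in(0,1/2)$ such that $q\ge\nn/2$ wherever $\rho\le\rho_0$.

Let $Z$ be a Jacobi field and let $\eta\in C_c^\infty$ be real. Subtracting $Q_\psi(Z,\eta^2Z)=0$ and $Q_\psi(Z,\eta\xi)=0$, respectively, we find
\begin{align}
Q_\psi(\eta Z)&=\int\frac{|Z|^2|\nabla\eta|^2}{1+\rho},\label{cut1}\\
Q_\psi(\eta Z,\xi)&=\int\nabla\eta\cdot\big[G(\alpha_Z\nabla\alpha-\alpha\nabla\alpha_Z+\omega_Z\nabla\omega-\omega\nabla\omega_Z)\label{cut2}\\
&\hspace{6em}+G'(\alpha\omega_Z-\alpha_Z\omega)\nabla\vartheta\big].\notag
\end{align}
In \eqref{cut2} we assume $|\psi|>1/2$ on the support of $\nabla\eta$, and $Z=\psi(\alpha_Z+i\omega_Z)$.

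Let $\psi$ be a vortex, with $\rho\le\rho_0$ outside $B_R$. Let $\cH_\psi$ be the Hilbert space of all $\xi\in H^1_{\rm loc}$ for which
\[
\|\xi\|^2=\|\xi\|_{H^1(B_R)}^2+\int_{r>R}\nn(\xi)<\infty .
\]
Truncation of $\omega$ and a logarithmic cutoff show that $C_c^\infty$ is dense in $\cH_\psi$. For large $C$, the form $Q_\psi(\xi)+C\|\xi\|^2_{L^2(B_R)}$ is equivalent to $\|\xi\|^2$, and its second term is compact. By the spectral theorem, $Q_\psi$ has finite index and a finite-dimensional kernel on $\cH_\psi$. Let $k(\psi)$ be the sum of the two dimensions. Using the corresponding eigenfunctions we also get:
\begin{itemize}
\item[($*$)] $Q_\psi\le0$ on a subspace of dimension $k(\psi)$. There are $k(\psi)$ functions in $L^2(B_R)$ such that $Q_\psi(\xi)>0$ for every nonzero $\xi\in\cH_\psi$ orthogonal to them in $L^2(B_R)$.
\end{itemize}

\begin{lemma}\label{null}
A vortex of degree $d$ satisfies $\nul\psi=2|d|+1$ and $k(\psi)=\ind\psi+\nul\psi$.
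\end{lemma}

\begin{proof}
\textbf{Step 1. A Jacobi field is bounded if and only if it lies in $\cH_\psi$.}
If $\xi$ is bounded, then $Q_\psi(\eta(\cdot/L)\xi)$ stays bounded as $L\to\infty$, by \eqref{cut1}. So $\xi\in\cH_\psi$ by \eqref{coer}.

Conversely, let $\xi\in\cH_\psi$. On unit discs near infinity, apply interior estimates to the Jacobi field $\xi-ci\psi$, where $c$ is the mean of $\omega$ over the disc. This gives $\alpha,\nabla\omega\in L^2\cap L^\infty$. The linearized current $G\nabla\omega+G'\alpha\nabla\vartheta$ extends to a smooth divergence free field on $\R^2$, and $\nabla\vartheta=O(1/r)$. By Lemma \ref{Lp},
\begin{equation}\label{jac}
\nabla\omega,\ \alpha\nabla\vartheta\in L^{3/2}\cap L^4\quad\text{near infinity}.
\end{equation}
So $\xi$ is bounded. This proves the formula for $k(\psi)$.

\medskip\noindent\textbf{Step 2. The linearized transformation.}
Let $\chi$ be a solution of \eqref{chi} for which $|\chi|/r$ has a positive finite limit. Dots denote linearized quantities. Let $\mathcal P(\psi,\chi)$ be the space of pairs $(\dot\psi,\dot\chi)$, where $\dot\psi$ is a bounded Jacobi field and $\dot\chi=O(r)$ solves the linearization of \eqref{chi}.

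Every bounded Jacobi field occurs in such a pair. Indeed, $\dot u$ is bounded by interior estimates. The linearized equations for $\dot f$ and $\dot g$ are compatible, by linearizing the identities at the start of Section \ref{s4}. By \eqref{logf} and \eqref{jac}, $\dot f/f$ is bounded. Hence $\nabla\dot g=O(r^{-2d})$, and $\dot g=O(r^{1-2d})$ after adding a constant. Then $\dot\chi=(\dot g-\chi\dot f)/f=O(r)$.

If $\dot\psi=0$, then $\dot\chi$ is a complex multiple of $1/f\sim r^{2d}$. Therefore
\begin{equation}\label{dimP}
\dim\mathcal P(\psi,\chi)=\begin{cases}\nul\psi,&d\ge1,\\\nul\psi+2,&d\le0.\end{cases}
\end{equation}

The proof of Lemma \ref{back} derives \eqref{sys} and \eqref{chi} for $(\tilde u,-\bar\chi)$ from the same equations for $(u,\chi)$ by pointwise algebra, without differentiating them. So it can be linearized. Since $|\dot\cR|\le C|\dot\chi|/D$ is bounded, we get a linear map $\mathcal P(\psi,\chi)\to\mathcal P(\tilde\psi,-\bar\chi)$. It is bijective by the last assertion of Lemma \ref{back}. For $d\le0$, \eqref{dimP} now gives $\nul\tilde\psi=\nul\psi+2$.

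For a constant vortex the Jacobi equations are $\Delta\alpha=\alpha$ and $\Delta\omega=0$, so $\nul\psi=1$. Lemma \ref{vortex}(d) and conjugation complete the induction.
\end{proof}

The stability of $\Psi_1$ is treated in \cite[Section 5]{CGLYY}. We give a short proof for the quadratic form, using a ground state identity of the kind employed for the GL vortex in \cite{DFK04}.

\begin{lemma}\label{stable}
$Q_{\Psi_1}\ge0$.
\end{lemma}

\begin{proof}
Since points have zero capacity, we may assume $\xi\in C_c^\infty(\R^2\setminus\{0\})$. Then $Q_{\Psi_1}(\xi)$ is the integral of the right side of \eqref{q}. We integrate the term $2G'\alpha\nabla\ell\cdot\nabla\alpha$ by parts, and use $G'=2G(1+G)$ together with
\[
\Delta\ell=(1+G)(|\nabla\vartheta|^2-|\nabla\ell|^2)-\tfrac12\rho(1+\rho).
\]
This gives
\begin{gather*}
Q_{\Psi_1}(\xi)=\int G(|\nabla\alpha|^2+|\nabla\omega|^2)+\frac{2G'}{r^2}\alpha\,\partial_\theta\omega+V_0\alpha^2,\\
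V_0=GG'\big(r^{-2}-|\nabla\ell|^2\big)+G|\Psi_1|^2(3-2|\Psi_1|^2).
\end{gather*}
As $|\nabla\ell|=4/(r(4+r^2))<1/r$, we have $V_0>0$. So the Fourier mode $m=0$ is nonnegative.

The remaining modes decouple into pairs $\alpha=A(r)\cos m\theta$, $\omega=B(r)\sin m\theta$, $m\ge1$, and their rotations by $\pi/(2m)$. Now $\Psi_1$ is the transform of $\psi\equiv1$ with $\chi=-z/2$. At this pair the linearized equations have the solution
\[
\dot\psi=i\im z^m,\qquad\dot\varphi=-2m\bar z^{m-1},\qquad\dot\chi=-\frac z2\Big(\bar z^m+\frac{m-1}{m+1}z^m\Big).
\]
Its image under the linearization of \eqref{BT} is a Jacobi field of $\Psi_1$ with
\[
A_m=-4mr^m\Big(\frac1{r^2}-\frac2{(m+1)(4+r^2)}\Big)<0,\qquad B_m=r^m\Big(\frac{4m}{r^2}+\frac{m-1}{m+1}\Big)>0 .
\]
Write $A=A_mh_1$ and $B=B_mh_2$. Testing the equations for $(A_m,B_m)$ with $(A_mh_1^2,B_mh_2^2)$, we see that this mode contributes
\[
\pi\int_0^\infty\Big[GA_m^2(\partial_rh_1)^2+GB_m^2(\partial_rh_2)^2-\frac{mG'}{r^2}A_mB_m(h_1-h_2)^2\Big]r\,dr\ge0 .\qedhere
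\]
\end{proof}

\section{Solutions with large parameter and the Morse index}\label{s7}

\begin{lemma}\label{jump}
Let $\psi$ be a vortex of degree $d\le-1$, and let $N=1-2d$. Then $\ind\psi_t=\ind\psi+N-1$ for all $t\in\C$.
\end{lemma}

\begin{proof}
\textbf{Step 1. The index does not depend on $t$.}
The map $t\mapsto\psi_t$ is continuous in $C^\infty_{\rm loc}$, so $\ind\psi_t$ is lower semicontinuous. By Lemma \ref{null}, $\nul\psi_t$ is constant. It therefore suffices to show that $k(\psi_t)$ is upper semicontinuous.

Suppose that $t_j\to t$ and $k(\psi_{t_j})>k(\psi_t)$. By \eqref{rhot}, one radius $R$ serves for all these solutions. By ($*$), there are nonzero $\xi_j$, orthogonal to the $k(\psi_t)$ functions attached to $\psi_t$, with $Q_{\psi_{t_j}}(\xi_j)\le0$. We can normalize $\|\xi_j\|_{L^2(B_R)}=1$, and then the norms $\|\xi_j\|$ are bounded. A subsequence converges weakly in $H^1_{\rm loc}$ to some nonzero $\xi\in\cH_{\psi_t}$. Since $q\ge0$ outside $B_R$, lower semicontinuity gives $Q_{\psi_t}(\xi)\le0$. This contradicts ($*$).

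\medskip\noindent\textbf{Step 2. Splitting of the vortex.}
After a phase rotation we may assume $c=1$ in \eqref{asym}. Take $t=L^N/(2N)$ with $L\to\infty$, and write $\psi^L=\psi_t$ and $Q_L=Q_{\psi^L}$. Let $\zeta_1,\dots,\zeta_N$ be the $N$-th roots of unity, and let $\Omega=\C\setminus\{0,\zeta_1,\dots,\zeta_N\}$. By \eqref{asym},
\[
L^{-N}\big(g(L\zeta)+t\big)=\frac{1-\zeta^N}{2N}+o(1+|\zeta|^N)
\]
uniformly in $\zeta$, and the convergence is $C^1$ near each $\zeta_j$. So $g+t$ has zeros $z_j=L(\zeta_j+o(1))$. As $f\le C(1+r)^{N-1}$, we also get $|\chi|\ge C^{-1}\min_{j\geq1}|z-z_j|$. With $z_0=0$, it follows from \eqref{rhot} that
\begin{equation}\label{unif}
1-|\psi^L|^2\le C\sum_{j=0}^N(1+|z-z_j|)^{-2}.
\end{equation}

On compact sets $|\chi|\to\infty$ and $\chi/|\chi|\to1$. For $j\geq1$, \eqref{chi} gives $\chi(z_j+z)\to-\zeta_j^{-2d}z/2$. Hence, in $C^\infty_{\rm loc}$,
\[
\psi^L\to-\psi,\qquad\psi^L(z_j+\cdot)\to\zeta_j^{-d}\Psi_1\quad(j\ge1).
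\]
Also $\psi^L(L\zeta)\to-e^{i\Theta}$ locally uniformly in $\Omega$, where $\Theta=d\arg\zeta+\arg(1-\zeta^N)$.

From now on $G$ and $\vartheta$ refer to $\psi^L$. For $z/L$ in a compact subset of $\Omega$, \eqref{der} and \eqref{unif} give $\nabla\vartheta=O(L^{-1})$ and
\[
\Delta\vartheta=-\nabla\log G\cdot\nabla\vartheta=O(L^{-3}).
\]
Thus local branches of $\vartheta(L\zeta)$ converge to $\Theta+\pi$ in $W^{2,p}_{\rm loc}(\Omega)$ for every $p<\infty$.

\medskip\noindent\textbf{Step 3. The limiting form.}
Choose cutoffs $\eta_j$, $1\le j\le N$, equal to $1$ near $\zeta_j$ and supported in disjoint closed discs which avoid $0$. For $\mathbf x=(x_1,\dots,x_N)\in\C^N$, regard each $x_j$ as a vector of $\R^2$ and put
\begin{gather*}
Z_j=L\,x_j\cdot\nabla\psi^L,\qquad T_L\mathbf x=\sum_j\eta_j(z/L)Z_j,\\
h_j=x_j\cdot\nabla\Theta=\im\Big[x_j\Big(\frac d\zeta+\sum_k\frac1{\zeta-\zeta_k}\Big)\Big].
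\end{gather*}
For real $\omega\in H^1_{\rm loc}(\C)$ with $\nabla\omega\in L^2$, define
\begin{gather*}
I(\mathbf x,\omega)=\sum_j\int h_j^2|\nabla\eta_j|^2+2\nabla\eta_j\cdot(h_j\nabla\omega-\omega\nabla h_j),\\
\mathcal Q(\mathbf x,\omega)=I(\mathbf x,\omega)+\int|\nabla\omega|^2 .
\end{gather*}

Suppose that $\mathbf x^L\to\mathbf x$ and that $\xi^L=\psi^L(\alpha^L+i\omega^L)$ satisfies $\int_{LK}\nn(\xi^L)\le C$ for all compact $K\subset\Omega$ and large $L$. Suppose also that $\omega^L(L\zeta)-c^L\rightharpoonup\omega$ in $H^1_{\rm loc}(\Omega)$ for some constants $c^L$. We claim that
\begin{equation}\label{cross}
Q_L(T_L\mathbf x^L)+2Q_L(T_L\mathbf x^L,\xi^L)\to I(\mathbf x,\omega).
\end{equation}
We may take $c^L=0$, because $i\psi^L$ is a Jacobi field. On the support of $\nabla\eta_j(\cdot/L)$, \eqref{der} and \eqref{unif} give $\alpha_{Z_j},\nabla\alpha_{Z_j}=O(L^{-1})$. By Step 2, $\omega_{Z_j}(L\zeta)\to h_j$ there, uniformly and in $H^1$. So the terms in \eqref{cut1} and \eqref{cut2} containing $\alpha^L$ or $\alpha_{Z_j}$ are $O(L^{-1})$, and the other terms give \eqref{cross}.

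Next we minimize $\mathcal Q$ in $\omega$. The function
\[
\omega_{\mathbf x}=h-\sum_j\eta_jh_j,\qquad h=\im\sum_k\frac{x_k}{\zeta-\zeta_k},
\]
is smooth on $\C$. It solves the Euler-Lagrange equation $-\Delta\omega=\sum_j(h_j\Delta\eta_j+2\nabla\eta_j\cdot\nabla h_j)$. Hence
\begin{equation}\label{min}
\mathcal Q(\mathbf x,\omega)=\mathcal W(\mathbf x)+\int|\nabla(\omega-\omega_{\mathbf x})|^2,\qquad
\mathcal W(\mathbf x)=\sum_j\int\nabla\eta_j\cdot(h_j\nabla h-h\nabla h_j).
\end{equation}
Near $\zeta_j$ we have $h-h_j=\im F_j$, where $F_j=\sum_{k\ne j}\frac{x_k-x_j}{\zeta-\zeta_k}-\frac{d\,x_j}\zeta$. By Green's formula, the $j$-th term of $\mathcal W$ is minus the flux of $h_j\nabla h-h\nabla h_j$ through a small circle around $\zeta_j$. This equals $2\pi\re\big(x_j\frac{dF_j}{d\zeta}(\zeta_j)\big)$. Therefore
\[
\mathcal W(\mathbf x)=2\pi\re\Big[\sum_{j<k}\frac{(x_j-x_k)^2}{(\zeta_j-\zeta_k)^2}+d\sum_j\frac{x_j^2}{\zeta_j^2}\Big].
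\]
Put $x_j=\zeta_jy_j$. We have
\[
(x_j-x_k)^2=\zeta_j\zeta_k(y_j-y_k)^2+(\zeta_j-\zeta_k)(\zeta_jy_j^2-\zeta_ky_k^2)
\]
and $\sum_{k\ne j}\zeta_j/(\zeta_j-\zeta_k)=(N-1)/2=-d$. It follows that
\[
\mathcal W(\mathbf x)=-2\pi\sum_{j<k}\frac{\re\big[(y_j-y_k)^2\big]}{|\zeta_j-\zeta_k|^2}.
\]
So $\mathcal W$ is negative definite on $E_-=\{\mathbf x: y_j\in\R,\ \sum y_j=0\}$ and positive definite on $E_+=iE_-$. Both spaces have real dimension $N-1$.

\medskip\noindent\textbf{Step 4. The lower bound.}
By logarithmic cutoffs, $\nabla\omega_{\mathbf x}$ is an $L^2$ limit of gradients of functions in $C_c^\infty(\Omega)$. So there is a linear map $\mathbf x\mapsto\hat\omega_{\mathbf x}\in C_c^\infty(\Omega)$ such that $\mathcal Q(\mathbf x,\hat\omega_{\mathbf x})$ is negative definite on $E_-$. Let $\xi_0$ range over a subspace of $C_c^\infty$ of dimension $\ind\psi$ on which $Q_{-\psi}$ is negative definite. For large $L$, the support of $\xi_0$ is disjoint from those of $T_L\mathbf x$ and $\hat\omega_{\mathbf x}(\cdot/L)$. By \eqref{cross},
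\[
Q_L\big(\xi_0+T_L\mathbf x+i\psi^L\hat\omega_{\mathbf x}(\cdot/L)\big)\to Q_{-\psi}(\xi_0)+\mathcal Q(\mathbf x,\hat\omega_{\mathbf x}).
\]
Hence $\ind\psi^L\ge\ind\psi+N-1$ for large $L$.

\medskip\noindent\textbf{Step 5. The upper bound.}
We show that $k(\psi^L)\le k(\psi)+N+1$ for large $L$. Since $\nul\psi^L=\nul\psi+2$, this will complete the proof.

By \eqref{unif} we can fix $R$ such that $1-|\psi^L|^2\le\rho_0$ on the complement $\Sigma$ of the discs $B^j=B_R(z_j)$, $0\le j\le N$. We take $R$ large enough for ($*$) to hold for $-\psi$. Decompose $\xi\in\cH_{\psi^L}$ as
\[
\xi=T_L\mathbf x+\xi_0,\qquad\xi_j=\xi_0-c_ji\psi^L\quad(1\le j\le N).
\]
Here $\mathbf x\in\C^N$ and $c_j\in\R$ are chosen so that $\xi_j$ is orthogonal in $L^2(B^j)$ to $\partial_x\psi^L$, $\partial_y\psi^L$ and $i\psi^L$, for each $j\geq1$. For large $L$ these three functions are independent on $B^j$, so $\mathbf x$ and $c_j$ are well defined and linear in $\xi$.

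By \eqref{q}, the bilinear density $q(i\psi^L,\cdot)$ vanishes on $\Sigma$. Testing the Jacobi equation of $i\psi^L$ with functions cut off just outside $B^j$, we get $\int_{B^j}q(i\psi^L,\cdot)=0$. Consequently
\begin{equation}\label{split}
Q_L(\xi_0)=\sum_{j=0}^N\int_{B^j}q(\xi_j)+\int_\Sigma q(\xi_0).
\end{equation}

Suppose that the claimed bound fails along a sequence $L\to\infty$. The space $E_+$ has codimension $N+1$. So there are nonzero $\xi$ with $Q_L(\xi)\le0$ such that $\mathbf x\in E_+$ and $\xi_0$ is orthogonal to the $k(\psi)$ functions attached to $-\psi$ by ($*$). Normalize them by
\begin{equation}\label{norm}
|\mathbf x|^2+\sum_{j=0}^N\|\xi_j\|_{H^1(B^j)}^2+\int_\Sigma\nn(\xi_0)=1 .
\end{equation}
Note that $\nn(\xi_j)=\nn(\xi_0)$ and $q(\xi_j)=q(\xi_0)$ on $\Sigma$. By the Poincar\'e inequality, along a subsequence $\mathbf x\to\mathbf x^\infty$ and $\xi_j(z_j+\cdot)\rightharpoonup\xi_j^\infty$ in $H^1_{\rm loc}$. Each $\xi_j^\infty$ lies in the space $\cH$ of the corresponding limit vortex. Likewise, the rescaled function $\omega(L\zeta)$ of $\xi_0$ converges weakly in $H^1_{\rm loc}(\Omega)$, modulo constants, to some $\omega^\infty$ with $\nabla\omega^\infty\in L^2$. Points are removable, so $\omega^\infty\in H^1_{\rm loc}(\C)$.

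Since $q\ge0$ on $\Sigma$, we obtain a lower bound for \eqref{split} by keeping only large fixed discs around the $z_j$ and a set $LK$ with $K\Subset\Omega$. We let $L\to\infty$ and then exhaust. By weak lower semicontinuity, \eqref{coer} and \eqref{cross},
\[
0\ge Q_{-\psi}(\xi_0^\infty)+\sum_{j=1}^NQ_{\zeta_j^{-d}\Psi_1}(\xi_j^\infty)+\mathcal Q(\mathbf x^\infty,\omega^\infty).
\]
All terms are nonnegative, by ($*$), Lemma \ref{stable} and \eqref{min}. So they all vanish, and $\xi_0^\infty=0$, $\mathbf x^\infty=0$. For $j\ge1$, $\xi_j^\infty$ lies in the kernel of its form. By Lemma \ref{null} this kernel is spanned by the three fields to which $\xi_j^\infty$ is orthogonal, so $\xi_j^\infty=0$.

Thus $\|\xi_j\|_{L^2(B^j)}\to0$ for all $j$, and $Q_L(\xi)=Q_L(\xi_0)+o(1)$ by \eqref{cross}. Now \eqref{split}, \eqref{norm} and the pointwise lower bounds for $q$ give $Q_L(\xi)\ge\frac14-o(1)$. This is a contradiction.
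\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The nullity is given by Lemma \ref{null}. Conjugation preserves the index and reverses the degree. Vortices of degree $0$ are constant and have index $0$ by \eqref{coer}. Vortices of degree $1$ are transforms of constants, and so have the form $c\Psi_1(\cdot-z_0)$ with $|c|=1$. Their index is $0$ by Lemma \ref{stable}.

A vortex of degree $n\ge2$ is a transform of a vortex of degree $1-n$, by Lemma \ref{vortex}(d). By induction and Lemma \ref{jump} with $N=2n-1$, its index is
\[
(n-1)(n-2)+2(n-1)=n(n-1).\qedhere
\]
\end{proof}

\end{document}
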